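# The probability that a random graph is H-free: asymptotic formulae up to the phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stark and Wormald found the probability that $G(n,p)$ or $G(n,m)$ is $H$-free, up to a factor $1+o(1)$, when the density is a power of $n$ below the critical density. For strictly 2-balanced $H$ we prove finite asymptotic formulae, in both models, for all densities up to the first phase transition inside the critical regime. For $G(n,p)$ the expansion holds to every order. For arbitrary $H$ we reduce the power of $n$ to a power of $\log n$.

## 1. Introduction

Let $H$ have $h$ vertices, $k\ge2$ edges and no isolated vertices. Let $P_p$ and $P_m$ be the probabilities that $G(n,p)$ and $G(n,m)$ are $H$-free. Put $N=\binom n2$, $d=m/N$ and
$$\chi=\max\Big\{\frac{h-v(F)}{k-e(F)}:\ F\subset H,\ 1\le e(F)<k\Big\}.$$
We call $H$ *strictly 2-balanced* if it contains a cycle and $\frac{e(F)-1}{v(F)-2}<\frac{k-1}{h-2}$ for every proper subgraph $F$ with $v(F)\ge3$. Then $\chi=\frac{h-2}{k-1}<1$. Cliques and cycles are examples.

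### Previous results

Stark and Wormald [1] determined $P_p$ and $P_m$ up to a factor $1+o(1)$ for strictly balanced $H$ and $p,d\le n^{-\chi-\delta}$, with $\delta>0$ fixed. Mousset, Noever, Panagiotou and Samotij [2] obtained $P_p$ in the same range for every $H$.

In the critical regime $p,d=\Theta(n^{-\chi})$, the asymptotics of the *logarithm* are known for strictly 2-balanced $H$. Jenssen, Perkins, Potukuchi and Simkin treated small constants [3, 4]. Kwan and Pham [6] treated all constants, as did [5] independently for $G(n,p)$. These results leave an error factor $\exp(o(n^{2-\chi}))$.

For triangles, asymptotic formulae are available again once $p$ reaches order $\sqrt{\log n/n}$ [7, 8]. To my knowledge none was known in between.

### New results

Let $H$ be strictly 2-balanced, and put
$$a=2k/|\mathrm{Aut}\,H|,\qquad \varepsilon=n^{-1/(k-1)},\qquad \phi(z)=z\log z-z+1 .$$
For a bounded symmetric measurable $w:[0,1]^2\to[0,\infty)$, let $t_H(w)$ be the homomorphism density of $H$, and set
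$$\mathrm{Ent}(w)=\int\phi(w),\qquad \Psi_\beta(w)=\mathrm{Ent}(w)+\frac\beta k\Big(t_H(w)-1-k\int(w-1)\Big).$$
Let $\beta_{\rm bin}$ be the supremum of the $\beta$ such that $\Psi_\beta(w)\ge0$ for all $w$. Define $\beta_{\rm unif}\ge\beta_{\rm bin}$ in the same way, using only $w$ with $\int w=1$.

**Theorem 1.** Let $H$ be strictly 2-balanced. There are functions $f_0,f_1,\dots$, depending only on $H$, with the following property. Fix $J$, and fix $b_0$ with $ab_0^{k-1}<\beta_{\rm bin}$. Define $b$ and $\beta$ by
$$\frac p{1-p}=b\,\mathrm e^{\beta}n^{-\chi},\qquad \beta=ab^{k-1}.$$
Then, uniformly for $0<b\le b_0$,
$$\log P_p=N\log(1-p)+Nn^{-\chi}\Big(\sum_{j<J}f_j(b)\varepsilon^j+O(\varepsilon^J)\Big).$$
Here $f_0=b(1+\frac{k-1}k\beta)$. Each $f_j$ is the integral from $0$ of a rational function with no pole in $[0,\infty)$, computable by a finite recursion.

The terms $j\le 2k-h$ therefore give $P_p$ up to a factor $1+o(1)$ in elementary functions of $b$. Further terms give relative error $n^{-A}$ for any $A$. Stark and Wormald suggested that such accuracy should be attainable in their range.

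**Theorem 2.** Let $H$ be strictly 2-balanced. There are elementary functions $\hat f_j$, computable from the $f_j$, with $\hat f_0(x)=-ax^k/k$, such that the following holds. Fix $x_0$ with $ax_0^{k-1}<\beta_{\rm unif}$. Uniformly for $x=n^\chi d\le x_0$,
$$P_m\sim\sqrt{1+(k-1)ax^{k-1}}\;\exp\Big(Nn^{-\chi}\sum_{j=0}^{2k-h}\hat f_j(x)\varepsilon^j\Big).$$

Multiplying by $\binom Nm$ gives the asymptotic number of $H$-free graphs with $m$ edges.

**Proposition 3 (the range).**

1. $\beta_{\rm bin}\ge1/(k-1)$.
2. If $H$ has the Sidorenko property (for example, $H$ is an even cycle), then $\beta_{\rm bin}=\infty$. Both theorems then cover the whole critical regime.
3. Both thresholds are sharp: beyond them even the leading terms are wrong.
4. For $H=K_3$, Theorem 1 covers $p\le c/\sqrt n$ for every $c$ below the phase transition $c^*\approx4.341$. Theorem 2 covers at least $m\le0.575\,n^{3/2}$.

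Parts 3 and 4 use [6]. The other proofs do not depend on [1–8]. For triangles we also evaluate $f_1$ and $\hat f_1$. We do not evaluate the higher coefficients.

Our last theorem needs no balance condition. Let $\sum c_jp^j$ be the Taylor series of $\log P_p$ at $0$. Let $\sum\hat c_jd^j$ be the value of
$$\sum_jc_jp^j+N\Big(d\log\frac dp+(1-d)\log\frac{1-d}{1-p}\Big)\tag{1}$$
at its formal stationary point $p=d+O(d^2)$.

**Theorem 4.** For every $H$ there is $C$ such that, for $p,d\le n^{-\chi}(\log n)^{-C}$ and every fixed $A$,
$$\log P_p=\sum_{j\le\log n}c_jp^j+O(n^{-A}),\qquad \log P_m=\sum_{j\le\log n}\hat c_jd^j+o(1).$$

### Method

In the critical regime, clusters of copies of $H$ of every size contribute to the leading term, so we cannot truncate by cluster size. We first prove that the dense graph of pairs that can be added to the random $H$-free graph is very regular (Sections 3–4). This makes high-order *centred* counts negligible (Section 5). At each order a triangular linear system remains (Section 6).

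The plan of combining concentration with exact recursions follows Borot and Guionnet's treatment of random matrices [9]. The recursions are of Kirkwood–Salsburg type. We also use the Stein–Chen method [10] and an exponential tilt in the spirit of [11]. The entropy bound uses Radhakrishnan's random-order method [12], which was applied to this problem in [5].

## 2. Preliminaries

Until Section 9, $H$ is strictly 2-balanced. Graphs are sets of pairs. For a subgraph $F$ of $H$, consider
$$h-v(F)-\chi(k-e(F))=\chi(e(F)-1)-(v(F)-2).\tag{2}$$
This is $0$ for $F=K_2$ and $F=H$. It is at most $-1/(k-1)$ for proper $F$ with $v(F)\ge3$. In particular $H$ has minimum degree at least $2$. Note also that $n^{-\chi}=\varepsilon^{h-2}$ and $n^\chi\le n\varepsilon$.

A *blocker* of a pair $e$ is a graph $B\not\ni e$ such that $B+e$ is a copy of $H$. Its *interior* is $V(B)\setminus e$, and every edge of $B$ meets the interior. The set $\mathcal B_e$ of blockers of $e$ in $K_n$ has size $a(n-2)_{h-2}$.

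**Lemma 5.**

(i) Let $\Gamma$ have bounded size and let $e\in\Gamma$. Then $\sum_{H'\ni e}n^{-\chi|H'\setminus\Gamma|}=O(1)$, the sum being over copies of $H$. The copies $H'\not\subseteq\Gamma$ with at least three vertices in $V(\Gamma)$ contribute $O(\varepsilon)$.

(ii) Let $B\in\mathcal B_e$, and suppose that every edge of $\Gamma$ meeting the interior of $B$ lies in $B$. Then any copy of $H$ in $\Gamma$ that meets this interior equals $B+e$.

*Proof.* For (i), group the copies by their intersection $F$ with $\Gamma$, counting shared vertices as part of $F$. There are $O(n^{h-v(F)})$ copies in each group. Apply (2).

For (ii), suppose that a copy $H'$ meets the interior in $U\ne\emptyset$ and has $s\le k-1$ edges meeting $U$. These edges and $e$ form a subgraph of $B+e$ on $|U|+2$ vertices. By (2), $\chi s\le|U|$, with equality only if this subgraph is $B+e$. Applying (2) to $H'-U$ gives $|U|\le\chi s$. Hence $B\subseteq H'$. The remaining edge of $H'$ avoids the interior, so it is $e$. ∎

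By (ii), attaching a blocker of a non-edge, with new interior vertices, preserves $H$-freeness.

**The measure.** We treat two cases together.

- *Binomial case.* Fix $b_0$ with $ab_0^{k-1}<\beta_{\rm bin}$. Let $T\equiv1$ and $b_1=\infty$.
- *Uniform case.* Fix $b_0<b_1<b_2<b_3$ with $ab_3^{k-1}<\beta_{\rm unif}$. Let $T$ equal $1$ on $[0,b_1]$, equal $\exp(-ab_0^{k-1})$ on $[b_2,\infty)$, and be linear in between.

For $0<b\le b_0$ put $\beta=ab^{k-1}$, $q=bn^{-\chi}$ and $\lambda=q\mathrm e^\beta$. Define a probability measure on $H$-free graphs on $[n]$ by
$$\mu(G)=Z^{-1}\lambda^{|G|}\prod_{0\le i<|G|}T(n^\chi i/N).$$
Then
$$\frac{\partial}{\partial b}\log Z=\frac{1+(k-1)\beta}{b}\,\mathbb E_\mu|G|.\tag{3}$$
Estimates are uniform in $b$ unless stated otherwise. "W.o.p." means with probability $1-O(n^{-A})$ for every fixed $A$.

Let $X_e=\mathbf 1(e\in G)$, and let $\kappa_e$ be the number of blockers of $e$ contained in $G$. Call $e$ *open* if $X_e=\kappa_e=0$. Put
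$$\tau=T(n^\chi|G|/N),\qquad W_e=\mathrm e^\beta\tau\,\mathbf 1(e\text{ open}),\qquad Y_e=\operatorname*{avg}_{B\in\mathcal B_e}W_B,\qquad \Phi_e=\tau \mathrm e^{\beta(1-Y_e)}.$$
A graph as a subscript denotes the product over its edges. These four quantities are bounded, and $\Phi_e$ is bounded away from $0$. Write $\bar\Phi=\operatorname{avg}_e\Phi_e$. For every function $g$,
$$\mathbb E_\mu[X_e\,g(G)]=q\,\mathbb E_\mu[W_e\,g(G+e)].\tag{4}$$

## 3. An approximate fixed-point equation

Put $\eta=\varepsilon^{1/4}$ and $\zeta=\varepsilon^{1/8}$. A *tilt* is a probability measure $\nu\propto \mathrm e^{\psi}\mu$, where $\psi=O(1/\eta)$ and adding an edge changes $\psi$ by $O(\eta)$. In particular $\mu$ is a tilt. For $F$ of bounded size and disjoint from $G$,
$$\nu(G\cup F)=\lambda^{|F|}\big(\tau^{|F|}+O(\eta)\big)\,\mathbf 1(G\cup F\text{ is $H$-free})\,\nu(G).\tag{5}$$
Hence $\nu(F\subseteq G)=O(\lambda^{|F|})$.

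Let $S_e(G)$ count the pairs $(H',f)$ where $H'$ is a copy of $H$, $e$ and $f$ are distinct edges of $H'$, and $H'-e-f\subseteq G$. Adding or deleting $e$ changes the openness of at most $S_e+1$ pairs. Choosing $j$ such pairs $(H',f)$ successively and using Lemma 5(i) gives
$$\mathbb E_\nu S_e(G\cup F)^j=O(n^{\chi j})\tag{6}$$
for fixed $j$ and bounded $F$.

Let $\mathcal A$ be the family of graphs with $S_e\le n\eta^2$ for all $e$. It is closed under taking subgraphs. By (6), $G\cup F\in\mathcal A$ w.o.p. under every tilt.

Call a function $g$ *slow* if $g=O(1)$ and deleting an edge from a graph in $\mathcal A$ changes $g$ by $O(\eta^2)$. Averages, products and Lipschitz functions of slow functions are slow. The function $\tau$ is slow. So are $Y_e$ and $\Phi_e$, since a given pair lies in an $O(1/n)$ fraction of $\mathcal B_e$.

**Lemma 6.** For every slow $g$ there is a tilt $\nu$ such that $g\le\mathbb E_\nu g+2\zeta$ w.o.p. under $\mu$.

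*Proof.* Since $\mathcal A$ is closed under subgraphs, $g|_{\mathcal A}$ is $O(\eta^2)$-Lipschitz in Hamming distance. Extend it to a bounded function $\tilde g$ on all graphs with the same Lipschitz constant, and take $\psi=\tilde g/\eta$.

Nonnegativity of relative entropy gives $\log\mathbb E_\mu\mathrm e^\psi\le\mathbb E_\nu\psi$. Hence $\mu(\tilde g>\mathbb E_\nu\tilde g+\zeta)\le \mathrm e^{-\zeta/\eta}$. Finally, $g=\tilde g$ w.o.p. under both measures. ∎

**Lemma 7.** Under any tilt, for slow $g$, bounded $F$ and $s\in[0,1]$:

(a) $\mathbb E[gW_Fs^{\kappa_e}]=\mathbb E[gW_F\mathrm e^{-(1-s)\beta Y_e}]+O(\eta)$ if $e\notin F$;

(b) $\mathbb E[gW_F]=\mathbb E[g\Phi_F]+O(\eta)$;

(c) $\mathbb E[gX_e]=q\,(\mathbb E[g\Phi_e]+O(\eta))$.

*Proof.* Take $B\in\mathcal B_e$ whose interior avoids $V(F)$. This excludes an $O(1/n)$ fraction of blockers. Put $\Gamma=B\cup F\cup\{e\}$. By Lemma 5(i), the following hold with probability $1-O(\varepsilon)$:

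- $G\cap\Gamma=\emptyset$ and $G\cup B\in\mathcal A$;
- every copy of $H$ in $G\cup\Gamma$ with at least two edges in $\Gamma$ lies in $\Gamma$.

On this event, $G\cup B$ is $H$-free exactly when all pairs of $B$ are open. Moreover, a blocker of a pair in $F+e$ that is created by adding $B$ must be $B$ itself, and $B$ is not a blocker of any pair of $F$. So adding $B$ raises $\kappa_e$ by one and changes $gW_F$ by $O(\eta)$. By (5), for $t\in[0,1]$,
$$\mathbb E[X_B\,gW_F\,t^{\kappa_e-1}]=q^{k-1}\big(\mathbb E[W_B\,gW_F\,t^{\kappa_e}]+O(\eta)\big).$$
Summing over $B$ gives
$$\mathbb E[gW_F\,\kappa_et^{\kappa_e-1}]=\beta\,\mathbb E[gW_FY_e\,t^{\kappa_e}]+O(\eta).$$
Apply this with $g\mathrm e^{-(t-s)\beta Y_e}$ in place of $g$. It says that $\mathbb E[gW_Ft^{\kappa_e}\mathrm e^{-(t-s)\beta Y_e}]$ has derivative $O(\eta)$ in $t$. Integrating from $s$ to $1$ proves (a).

On $H$-free graphs, $W_e=\mathrm e^\beta\tau(\mathbf 1(\kappa_e=0)-X_e)$, and $\mathbb EX_e=O(\varepsilon)$. So (a) with $s=0$ lets us replace the factors $W_e$ by $\Phi_e$ one at a time. This proves (b). Part (c) follows from (5) and (b). ∎

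Define
$$\xi_e=Y_e-\operatorname*{avg}_{B\in\mathcal B_e}\Phi_B,\qquad \xi_0=n^\chi|G|/N-b\bar\Phi .$$
Part (b) with $g=\xi_e$ gives $\mathbb E_\nu\xi_e^2=O(\eta)$. Let $\xi_0'$ be $\xi_0$ truncated to $[-1,1]$. It is slow, and (c) gives $\mathbb E_\nu(\xi_0')^2\le\mathbb E_\nu\xi_0\xi_0'=O(\eta)$. Applying Lemma 6 to $|\xi_e|$ and $|\xi_0'|$, we find that w.o.p. under $\mu$,
$$|\xi_0|+\max_e|\xi_e|=O(\zeta).\tag{7}$$

## 4. Concentration

Call $G$ *typical* if $n^\chi|G|/N=b+O(\zeta)$ and $Y_e,\Phi_e=1+O(\zeta)$ for every $e$, with suitably large implicit constants. Put $\theta=\operatorname{avg}_e|\Phi_e-1|$ and
$$\alpha=\frac1{2k}\sum_{v\in V(H)}\deg(v)(\deg(v)-1).$$
Thus $\alpha$ is the mean degree of $u$ in a random blocker of $uv$.

**Lemma 8.** There is $\theta_0>0$ such that, for large $n$, every $G$ satisfying (7) and $\theta\le\theta_0$ is typical.

*Proof.* For small $\theta_0$, the bound on $\xi_0$ gives $n^\chi|G|/N<b_1$, so $\tau=1$. Hence
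$$\log\Phi_e=\beta\big(1-\operatorname*{avg}_{B\in\mathcal B_e}\Phi_B\big)+O(\zeta).\tag{8}$$
Put $\Delta_e=\Phi_e-1$, $\bar\Delta_u=\operatorname{avg}_v\Delta_{uv}$, $\bar\Delta=\operatorname{avg}_e\Delta_e$ and $s_u=\operatorname{avg}_v|\Delta_{uv}|$. Let $Q$ be the probability generating function of the degree of $u$ in a random blocker of $uv$. In (8), replace the factors on edges not containing $u$ by $1$:
$$\Phi_{uv}=\exp\big(\beta(1-Q(1+\bar\Delta_u))\big)+O(s_v+\theta+\zeta).$$
Average over $v$. The function $z-\exp(\beta(1-Q(z)))$ has slope at least $1$ on $[0,\infty)$ and vanishes at $1$. So $\bar\Delta_u=O(\theta+\zeta)$, and therefore $|\Delta_{uv}|=O(s_v+\theta+\zeta)$. Averaging over $v$ again gives $s_u=O(\theta+\zeta)$ for every $u$. Thus $\|\Delta\|_\infty=O(\theta+\zeta)$.

Now linearise (8):
$$\Delta_{uv}=-\beta\big(\alpha\bar\Delta_u+\alpha\bar\Delta_v+(k-1-2\alpha)\bar\Delta\big)+O(\|\Delta\|_\infty^2+\zeta).$$
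Averaging over $u$ and $v$ shows that $(1+(k-1)\beta)\bar\Delta$ is of the order of the error term. Averaging over $v$ shows the same for $(1+\alpha\beta)\bar\Delta_u$. Hence $\|\Delta\|_\infty=O(\|\Delta\|_\infty^2+\zeta)$. For small $\theta_0$ this forces $\|\Delta\|_\infty=O(\zeta)$, and (7) gives the remaining assertions. ∎

Put $\delta(b)=f_0(b)-n^\chi N^{-1}\log Z$, with $f_0$ as in Theorem 1.

**Lemma 9.** Fix $b_*>0$. For $b\in[b_*,b_0]$ and every tilt $\nu$, we have $\mathbb E_\nu\theta^2\le C\delta(b)+o(1)$.

*Proof.* Expectations are under $\nu$, and $\mathsf H$ denotes Shannon entropy. Since $T\le1$ and $\nu$ has relative entropy $O(1/\eta)$ with respect to $\mu$,
$$\log Z\le \mathsf H(G)+\mathbb E|G|\log\lambda+o(qN).$$

*Side information.* Given $G$, sample $\lceil\log^2n\rceil$ random vertex sets of size $h-2$. For each set $U$, average $W_B$ over the blockers of $e$ with interior $U$, using $0$ if $U$ meets $e$. Let $\hat Y_e$ be the mean of these values. By Hoeffding's inequality, some choice of sets gives $\hat Y_e=Y_e+o(1)$ for all $e$. Fix such a choice for each $G$.

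Let $\Xi$ record these sets, the number $|G|$, and which pairs meeting the sets are open. Then $\Xi$ determines $\tau$ and all $\hat Y_e$, and $\mathsf H(\Xi)=O(n\log^2n)=o(qN)$.

*Random order.* Give the pairs independent uniform times $t_e\in[0,1]$, and reveal them in this order. Let $I_e$ indicate that no blocker of $e$ in $G$ is fully revealed before $e$. Put
$$\rho_e=q\Phi_e\exp(\beta t_e^{k-1}Y_e),$$
and let $\hat\rho_e=(1+o(1))\rho_e$ be the same expression computed from $\hat Y_e$.

If $I_e=0$ then $X_e=0$. Otherwise, predict $X_e=1$ with odds $\hat\rho_e$. The chain rule and the cross-entropy bound give
$$\mathsf H(G\mid\Xi)\le\sum_e\mathbb E[I_e\log(1+\hat\rho_e)-X_e\log\hat\rho_e].$$
Consequently
$$\log Z\le\sum_e\mathbb E\big[X_e\log(\lambda/\rho_e)+I_e\rho_e\big]+o(qN).$$

By Lemma 7(c), the first term in the bracket has mean $q\,\mathbb E[\Phi_e(\beta-\log\Phi_e-\beta Y_e/k)]+o(q)$.

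By Lemma 5(i), the blockers of $e$ in $G$ are edge-disjoint with probability $1-O(\varepsilon)$. In that case $\mathbb E[I_e\mid G,t_e]=(1-t_e^{k-1})^{\kappa_e}$. By Lemma 7(a), the second term therefore has mean $q\,\mathbb E\Phi_e+o(q)$.

Regard $\Phi$ as a step function on $[0,1]^2$, equal to $1$ on the diagonal blocks. Lemma 7(b) gives $\mathbb E\operatorname{avg}_e\Phi_eY_e=\mathbb E\,t_H(\Phi)+o(1)$. Collecting terms,
$$b\,\mathbb E\Psi_\beta(\Phi)\le\delta(b)+o(1).\tag{9}$$

*Stability.* In the binomial case choose $\beta'\in(ab_0^{k-1},\beta_{\rm bin})$. Then
$$\Psi_\beta=(1-\beta/\beta')\,\mathrm{Ent}+(\beta/\beta')\Psi_{\beta'}\ge c\,\mathrm{Ent}$$
for a constant $c>0$. In the uniform case, write $w=zw'$ with $\int w'=1$. Then
$$\Psi_\beta(w)=z\Psi_{\beta z^{k-1}}(w')+\phi(z)+\tfrac\beta k\big(z^k-1-k(z-1)\big),\qquad \mathrm{Ent}(w)=z\,\mathrm{Ent}(w')+\phi(z).$$
The same interpolation gives $\Psi_\beta(w)\ge c\,\mathrm{Ent}(w)$ whenever $bz\le b_3$.

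This condition holds for $w=\Phi$ with probability $1-o(1)$. Indeed, if $n^\chi|G|/N\ge b_2$ then $\Phi\le1$. Otherwise $b\bar\Phi\le b_2+|\xi_0|$, and $\xi_0\to0$ in probability.

Finally, $\mathrm{Ent}(\Phi)\ge c'\theta^2$ because $\Phi$ is bounded. The lemma follows from (9). ∎

**Proposition 10.** Under $\mu$, $G$ is typical w.o.p.

*Proof.* Choose $b_*$ small. For $b\le b_*$, (7) implies $\tau=1$, and then $\theta=O(\beta)\le\theta_0$. So Lemma 8 proves the claim for these $b$.

We have $f_0'=1+(k-1)\beta$. By (3) and Lemma 7(c), $|\delta'(b)|\le C\mathbb E_\mu\theta+o(1)$ for all $b\le b_0$. Since $\delta(0+)=0$, it follows that $\delta(b_*)=o(1)$.

On the event (7), Lemma 8 gives $\theta\le\theta^2/\theta_0+O(\zeta)$. With Lemma 9 this yields $\delta'\le C'\delta+o(1)$ on $[b_*,b_0]$. Grönwall's inequality gives $\delta\le o(1)$ there.

Lemma 9 now shows that $\mathbb E_\nu\theta=o(1)$ for every tilt. Since $\theta$ is slow, Lemma 6 gives $\theta\le\theta_0$ w.o.p. Apply Lemma 8. ∎

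## 5. High-order centred counts are negligible

From now on all expectations are under $\mu$. Fix a graph $F$ and a list $M=(e_1,\dots,e_L)$ of pairs outside $F$, with repetitions allowed. Let $E_M$ be the set of these pairs, and put $\kappa_M=\sum_{e\in E_M}\kappa_e$.

For $I\subseteq[L]$, call a tuple $B_I=(B_i)_{i\in I}$ with $B_i\in\mathcal B_{e_i}$ *proper* if the pairs $(e_i,B_i)$ are distinct and no $B_i$ contains a pair of $E_M$. For $t\in[0,1]$ define
$$\Sigma(F,M,t)=q^{-|F|}\sum_{I\subseteq[L]}(-\beta)^{L-|I|}\sum_{B_I\text{ proper}}\mathbb E\Big[t^{\kappa_M-|I|}\,;\ F\cup\bigcup_{i\in I}B_i\subseteq G,\ G\cap E_M=\emptyset\Big].$$

**Lemma 11.** There is $L_0=L_0(H,J,|F|)$ such that $\Sigma(F,M,t)=O(\varepsilon^J)$, uniformly in $t$, for every fixed $M$ of length $L\ge L_0$.

*Proof.* **Step 1: centring.** In each term write $G$ as the disjoint union of a graph $G'$ and $F\cup\bigcup_IB_i$. There are polynomially many tuples, so by Proposition 10 atypical $G'$ contribute $O(n^{-A})$.

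For typical $G'$ the factors $T$ equal $1$. Up to this error, $\Sigma$ is therefore $(\lambda/q)^{|F|}$ times the $\mu$-expectation, over typical $G'$, of
$$\sum_I(-\beta)^{L-|I|}\sum_{B_I}w_I,\qquad w_I=\lambda^{|\bigcup_IB_i\setminus F|}\,t^{\kappa_M(G)-|I|}.\tag{10}$$
Here we set $w_I=0$ unless $B_I$ is *admissible*. This means that $B_I$ is proper, $G'$ is disjoint from $F\cup E_M\cup\bigcup_IB_i$, and $G=G'\cup F\cup\bigcup_IB_i$ is $H$-free.

Put $\omega_i=\lambda^{k-1}\mathbf 1(\text{all pairs of $B_i$ are open in }G')$ and $\Lambda_i=\sum_{B_i}\omega_i$. Typicality gives $\Lambda_i=\beta+O(\zeta)$. Substituting $-\beta=(\Lambda_i-\beta)-\Lambda_i$ turns (10) into
$$\sum_{K\subseteq[L]}\ \prod_{i\notin K}(\Lambda_i-\beta)\sum_{B_K}u_K,\qquad u_K=\sum_{I\subseteq K}w_I\prod_{i\in K\setminus I}(-\omega_i),$$
where $B_K$ ranges over all tuples of blockers.

We show that $\mathbb E\sum_{B_K}|u_K|$ is always $O(1)$, and is $O(\varepsilon^J)$ if $|K|>K_0(H,J,|F|)$. Since $\zeta^8=\varepsilon$, the lemma follows with $L_0=K_0+8J$.

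**Step 2: cancellation.** Put $\Gamma_0=F\cup E_M\cup\bigcup_KB_i$. Call $i\in K$ *isolated* if the interior of $B_i$ avoids $V(F\cup E_M)$ and every $V(B_j)$ with $j\in K-i$. A *witness* for $i$ is a copy $H_i\not\subseteq\Gamma_0$ of $H$ in $G'\cup\Gamma_0$ that contains an edge of $B_i$ and another edge of $\Gamma_0$.

Suppose that $i$ is isolated and has no witness. We claim that $w_{I+i}=w_I\omega_i$ for all $I\subseteq K-i$, so that $u_K=0$.

Both sides vanish unless $B_I$ is admissible and all pairs of $B_i$ are open, so assume this. A copy of $H$ in $G'\cup\Gamma_0$ through an edge of $B_i$ must then use another edge of $\Gamma_0$. As there is no witness, the copy lies in $\Gamma_0$. By Lemma 5(ii) it equals $B_i+e_i$. Thus adding $B_i$ preserves admissibility, adds $k-1$ edges, and raises $\kappa_M$ by exactly one. This proves the claim.

**Step 3: the surviving terms.** Fix $I\subseteq K$, and take a union bound over a witness for each isolated index. Starting from $F\cup E_M$, add the following objects one at a time: first the $B_i$ with $i\in I$, which form a proper tuple, then the other $B_i$, then the witnesses.

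A blocker with $i\notin I$ has weight $\lambda^{k-1}$. Every other object has weight $\lambda^s$, where $s$ is the number of new edges it adds. The product of the weights bounds $w_I\prod_{K\setminus I}\omega_i$ times the probability that the witnesses are present. There are three kinds of step.

- *Fresh:* a blocker whose interior vertices are all new. The total weight of the choices is $O(1)$.
- *Idle:* a blocker with $i\in I$, or a witness, that adds no edge. The total weight is $O(1)$.
- *Costly:* any other step. The total weight is $O(\varepsilon)$. If an edge is added, this is Lemma 5(i). Otherwise there are $O(1)$ choices, each of weight $\lambda^{k-1}$.

It remains to bound $|K|$ when there are fewer than $J$ costly steps.

Suppose that the interior of a fresh blocker $B_i$ meets no costly object. Then all edges of the final graph at this interior belong to $B_i$. By Lemma 5(ii), $B_i+e_i$ is the only copy of $H$ in the final graph meeting this interior.

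Any other blocker $B_j$ meeting the interior would be idle and later than $B_i$, so $i,j\in I$. It would also satisfy $(e_j,B_j)=(e_i,B_i)$, contradicting properness. Hence $i$ is isolated. But its witness would have to be $B_i+e_i\subseteq\Gamma_0$, which is impossible.

So every fresh blocker has an interior vertex in a costly object. Fresh interiors are disjoint, so there are at most $hJ$ fresh blockers.

Each idle blocker lies in the union of $F$ and the fresh and costly blockers. This union has at most $|F|+k(h+1)J$ edges. The pairs $(e_i,B_i)$ for idle blockers are distinct, and $e_i\subseteq V(B_i)$. Their number, and hence $|K|$, is therefore bounded in terms of $H$, $J$ and $|F|$. ∎

## 6. The expansion: proof of Theorem 1

For a fixed graph $F$ let $r(F)=q^{-|F|}\mu(F\subseteq G)$. This is $O(1)$ and depends only on the isomorphism type of $F$. Extend $r$ linearly to formal combinations of graphs.

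Let $y_eF$ be the average of $F\cup B$ over the blockers $B$ of $e$ whose interior is a given set of previously unused vertices. Put $z_e=\beta(y_e-1)$ and $z_M=z_{e_1}\cdots z_{e_L}$. These operators commute.

A *correction* is a finite sum of terms $c\,b^i\varepsilon^jr(F')$ with $c\in\mathbb Q$, $i\ge0$ and $j\ge1$.

**Lemma 12.** Fix $J$. If $e\notin F$, the graph $F+e$ is $H$-free, and $L$ is large in terms of $J$ and $|F|$, then
$$r(F+e)=\sum_{\ell<L}\frac{(-1)^\ell}{\ell!}\,r(z_e^\ell F)+\text{correction}+O(\varepsilon^J).\tag{11}$$
If $M$ is long in terms of $J$ alone, then
$$r(z_M\emptyset)=\text{correction}+O(\varepsilon^J).\tag{12}$$

*Proof.* We first show that if $F+e$ is $H$-free for all $e\in E_M$, then
$$\Sigma(F,M,1)=r(z_MF)+\text{correction}.\tag{13}$$
Group the proper tuples into orbits under permutations fixing $V(F\cup E_M)$ pointwise, and let $v_0$ be the size of this set. Ignore the condition $G\cap E_M=\emptyset$ for the moment.

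An orbit with $v$ new vertices and $s$ new edges contributes $(-\beta)^{L-|I|}$ times a rational multiple of $(n-v_0)_vq^s\,r(F\cup\bigcup B_i)$. Here $n^vq^s=b^s\varepsilon^j$ with $j=(h-2)s-(k-1)v$, and $(n-v_0)_v/n^v$ is a polynomial in $\varepsilon$ with constant term $1$.

Add the blockers one at a time. By (2), fresh and idle steps contribute $0$ to $j$, and costly steps contribute at least $1$. The first non-fresh step cannot be idle, by Lemma 5(ii), properness and the $H$-freeness of $F+e_i$. So $j=0$ only when all steps are fresh. Those tuples give $r(z_MF)$ plus a correction.

Imposing $G\cap E_M=\emptyset$ by inclusion–exclusion adds terms with a further factor $q=b\varepsilon^{h-2}$. This proves (13), and Lemma 11 then gives (12).

For (11), put
$$\Theta(s)=q^{-|F|}\mathrm e^{s\beta}\,\mathbb E[X_F(1-X_e)(1-s)^{\kappa_e}].$$
We have $\mu(F\subseteq G,\ \tau\ne1)\le\lambda^{|F|}\mu(G\text{ is atypical})$. So (4) gives $r(F+e)=\Theta(1)+O(n^{-A})$. Also $\Theta(0)=r(F)-qr(F+e)$, and for $\ell\ge1$,
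$$\Theta^{(\ell)}(s)=(-1)^\ell \mathrm e^{s\beta}\,\Sigma\big(F,(e,\dots,e),1-s\big),$$
where $e$ is repeated $\ell$ times. Apply Taylor's theorem at $0$, using (13) for the coefficients and Lemma 11 for the remainder. ∎

Let $\mathcal R=\mathbb Q\big[b,\ (1+\alpha\beta)^{-1},\ (1+(k-1)\beta)^{-1}\big]$. Call a function of $(n,b)$ *$J$-expandable* if it equals $\sum_{j<J}R_j(b)\varepsilon^j+O(\varepsilon^J)$ with all $R_j\in\mathcal R$. These functions form an $\mathcal R$-module.

**Proposition 13.** Every $r(F)$ is $J$-expandable for every $J$.

*Proof.* We use induction on $J$. The case $J=0$ is the bound $r(F)=O(1)$. Write $\equiv$ for equality modulo $J$-expandable functions. By induction, every correction is $\equiv0$.

Put $s(M)=r(z_M\emptyset)$. If $F$ contains $H$, then $r(F)=0$. Otherwise, use (11) to remove the original edges of $F$ one at a time. All graphs that arise are $H$-free by Lemma 5(ii). Hence $r(F)$ is congruent to a finite rational combination of the $s(M)$.

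For the empty list, $s=1\equiv0$. For all sufficiently long lists, $s(M)\equiv0$ by (12). We treat the other lengths by downward induction.

Suppose that $s\equiv0$ on all lists longer than $\ell\ge1$, and let $M$ have length $\ell-1$. By definition,
$$s(M+uv)=\beta\big(\operatorname*{avg}_Br(z_MB)-s(M)\big),$$
where $B$ runs over the blockers of $uv$ on a new interior. The graphs occurring in $z_MB$ are $H$-free. Removing the edges of $B$ by (11) gives
$$r(z_MB)\equiv s(M)-\sum_{f\in B}s(M+f),$$
because all other terms involve lists longer than $\ell$.

Write $s_{uv}=s(M+uv)$, and let each $*$ denote a new vertex. We obtain
$$s_{uv}\equiv-\beta\big(\alpha s_{u*}+\alpha s_{v*}+(k-1-2\alpha)s_{**}\big).$$
Taking $u$ and $v$ both new gives $(1+(k-1)\beta)s_{**}\equiv0$. Taking only $v$ new then gives $(1+\alpha\beta)s_{u*}\equiv0$. Both factors are units in $\mathcal R$, so $s_{uv}\equiv0$. ∎

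**Remark 14.** This proof is a finite recursion for the coefficients, and the recursion does not involve $b_0$ or $T$. It also shows that, at each order in $\varepsilon$, equations (11), (12) and $r(\emptyset)=1$ have only one solution on $H$-free graphs. At order zero this solution is the constant $1$.

Write $r(K_2)=\sum_{j<J}R_j(b)\varepsilon^j+O(\varepsilon^J)$, so that $R_0=1$. Since $\mathbb E|G|=Nq\,r(K_2)$, integrating (3) gives
$$\log Z=Nn^{-\chi}\Big(\sum_{j<J}f_j(b)\varepsilon^j+O(\varepsilon^J)\Big),\qquad f_j(b)=\int_0^b\big(1+(k-1)au^{k-1}\big)R_j(u)\,du.\tag{14}$$
In the binomial case $P_p=(1-p)^NZ$ with $\lambda=p/(1-p)$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

Use the uniform case with $b_0>x_0$. Take $J=2k-h+1$, so that the error in (14) is $o(1)$. Put $R=\sum_{j<J}R_j\varepsilon^j$, and choose $b$ so that $bR(b)=x$. By the implicit function theorem, $b$ is analytic in $(x,\varepsilon)$ near $[0,x_0]\times\{0\}$, and $b=x(1+O(\varepsilon))$.

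By passing to subsequences, we may assume that $m\to\infty$ or that $m$ is bounded. Suppose first that $m\to\infty$.

**Central limit theorem.** As a function of $\log\lambda$, the main term of (14) has first derivative $m$ at the chosen point. In any shrinking neighbourhood of that point, its second derivative is asymptotic to
$$\sigma^2=m/\big(1+(k-1)ax^{k-1}\big).$$
Evaluating (14) at $\lambda$ and $\lambda\mathrm e^{s/\sigma}$ gives $\mathbb E\,\mathrm e^{s(|G|-m)/\sigma}\to\mathrm e^{s^2/2}$ for each real $s$. So $(|G|-m)/\sigma$ is asymptotically standard normal.

**Local limit theorem.** Let $\pi_j=\mu(|G|=j)$ and $g=|G|-q\sum_eW_e$. Summing (4) over $e$ gives
$$(j+1)\pi_{j+1}-j\pi_j=-\mathbb E[g\,;\,|G|=j],\qquad \mathbb Eg^2=q\sum_e\mathbb E\big[W_e\,(g(G+e)-g(G))\big].$$
Since $|g(G+e)-g(G)|\le\lambda S_e+O(1)$, (6) gives $\mathbb Eg^2=O(m)$.

Fix $\gamma>0$. For $m\le j\le m+\gamma\sigma$, telescoping, Cauchy–Schwarz and the central limit theorem give
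$$|j\pi_j-m\pi_m|=O\big(\sqrt{m(\gamma+o(1))}\big).$$
Multiply by $\sigma/m$ and average over these $j$. Letting $n\to\infty$ and then $\gamma\to0$ gives $\sigma\pi_m\to(2\pi)^{-1/2}$.

**The formula.** The cutoff $T$ does not affect graphs with $m$ edges, so $P_m=\pi_mZ\lambda^{-m}/\binom Nm$. Stirling's formula gives
$$\log P_m=Nn^{-\chi}\mathcal G(x,\varepsilon)+\log(\sqrt m/\sigma)+o(1),$$
where, with $d=x\varepsilon^{h-2}$,
$$\mathcal G=\sum_{j<J}f_j(b)\varepsilon^j+x\Big(\log R(b)-ab^{k-1}+\frac{(1-d)\log(1-d)}d\Big).\tag{15}$$
This function is analytic near $[0,x_0]\times\{0\}$ and vanishes at $x=0$. Let $\hat f_j(x)$ be its Taylor coefficients in $\varepsilon$. They are elementary, and $\hat f_0=-ax^k/k$. The Taylor remainder contributes $O(Nn^{-\chi}\varepsilon^J)=o(1)$.

If $m$ is bounded, then $x\to0$. The claimed exponent is $O(mx^{k-1}+m\varepsilon)=o(1)$, and the expected number of copies of $H$ is $O(mx^{k-1})=o(1)$. So both sides tend to $1$. ∎

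## 8. The range, and the second term for triangles

**Proof of Proposition 3.**

*Part 1.* Let $\gamma=(k-1)\beta<1$. The quantity $k\Psi_\beta(w)$ is the average of
$$\sum_i\phi(w_i)+\beta\Big(\prod_iw_i-1-\sum_i(w_i-1)\Big),$$
where $w_1,\dots,w_k$ are the values of $w$ on the edges of a randomly placed $H$. This function attains its minimum on $[0,\infty)^k$ in the interior, at a point where $w_i=\exp(\beta(1-\prod_{j\ne i}w_j))$.

Let $u$ and $v$ be the largest and smallest of the $w_i^{k-1}$ there, and put $\omega(z)=\mathrm e^{\gamma(1-z)}$. Then $u\le\omega(v)$ and $v\ge\omega(u)$. Hence $u\le\omega(\omega(u))$ and $v\ge\omega(\omega(v))$. Since $(\omega\circ\omega)'\le\gamma\mathrm e^{\gamma-1}<1$, we get $u\le1\le v$. So the minimum is $0$.

*Part 2.* The Sidorenko property gives $t_H(w)\ge(\int w)^k\ge1+k\int(w-1)$.

*Part 3.* Kwan and Pham [6, Corollary 1.2] prove that if $n^\chi p\to c>0$, then
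$$-\frac{\log P_p}{pN}\to\min_{0\le U\le1}\Big(\mathrm{Ent}(U)+\frac{ac^{k-1}}k\,t_H(U)\Big).\tag{16}$$
If $n^\chi d\to c$, they prove the same for $-m^{-1}\log P_m$, with the minimum over $U\ge0$ satisfying $\int U=1$.

The restriction $U\le1$ in (16) is immaterial, since truncation decreases both terms. Substituting $c=b\mathrm e^\beta$ and $U=\mathrm e^{-\beta}w$ gives
$$\log P_p=-pN+Nn^{-\chi}\big(f_0(b)-b\inf\Psi_\beta+o(1)\big).$$
Likewise, with $\beta=ax^{k-1}$,
$$\log P_m=-m\Big(\beta/k+\inf_{\int w=1}\Psi_\beta(w)+o(1)\Big).$$
Beyond the respective thresholds these infima are negative.

*Part 4.* By [6, Theorem 1.6 and the discussion following it], whose proof is computer-assisted, a constant minimises (16) for $K_3$ exactly when $c\le c^*\approx4.341$. This corresponds to $b\approx1.152$. Finally, $\beta_{\rm unif}\ge\beta_{\rm bin}$. ∎

**The second term for triangles.** Here $a=\alpha=1$, $\beta=b^2$ and $q=b\varepsilon$. Let $\mathrm{ch}(F)$ count the two-edge paths in $F$, and let $\mathrm{cp}(F)$ count the pairs with a common neighbour. We claim that, for triangle-free $F$,
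$$r(F)=1+q\rho(F)+O(\varepsilon^2),\qquad \rho(F)=A|F|+C\,\mathrm{ch}(F)-\mathrm{cp}(F),$$
for suitable $A$ and $C$. By Remark 14 it suffices to check (11) and (12) at order $\varepsilon$.

Let $F+uv$ be triangle-free. Put $D=\deg_Fu+\deg_Fv$ and $D'=\mathrm{cp}(F+uv)-\mathrm{cp}(F)$. Substituting the claim into $q^{-|F|}\mathbb E[X_F(1-X_{uv})(\kappa_{uv})_j]$ gives, to first order,
$$\beta^j\Big(1+q\Big[\rho(F)-1+j\big(2A+C+(C-1)D+D'/\beta\big)+(2C-1)\tbinom j2\Big]\Big).$$
The term $D'/\beta$ comes from blockers using an edge of $F$. The constant $-1$ is the sum of $-\mathbf 1(j\ge1)$, from $\mathrm{cp}$, and $-\mathbf 1(j=0)$, from excluding $uv\in G$. Equation (11) becomes
$$A+CD=-1-\beta\big(2A+C+(C-1)D\big)+(2C-1)\beta^2/2.$$
It holds for
$$C=\frac\beta{1+\beta},\qquad (1+2\beta)A=1-2\beta+\frac{\beta^2}2-\frac2{1+\beta}.$$

In (12) the same two indicators again sum to a constant. The only overlaps of order $\varepsilon$ are two or three blockers inside a three-edge star. So the first-order parts of the normalised joint factorial moments are polynomials of degree at most $3$ in the multiplicities. Their differences of order at least $4$ vanish, as required.

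Now $R_1=bA$, and (14) and (15) give
$$f_1=\frac{b^2}2-\frac{b^4}2+\frac{b^6}{12}-\log(1+b^2),\qquad \hat f_1=x^2-\frac{x^4}2+\frac{x^6}{12}-\log(1+x^2).$$
The first Taylor term $-x^6/4$ of $\hat f_1$ recovers the term $-n^4d^6/8$ found in [1].

## 9. Proof of Theorem 4

Let $H$ be arbitrary, and let $\mu$ be $G(n,p)$ conditioned to be $H$-free. Put $\varrho(F)=p^{-|F|}\mu(F\subseteq G)\in[0,1]$, $J=\lfloor\log n\rfloor$ and $y=n^\chi p$.

Let $F+e$ be $H$-free, with $e\notin F$ and $|F|\le J$. Let $\mathcal U$ be the family of unions of sets $B\setminus F$ with $B\in\mathcal B_e$, including the empty union. When $F\subseteq G$,
$$\mathbf 1(\kappa_e=0)=\sum_{U\in\mathcal U}\gamma_UX_U .$$
Here $\gamma_\emptyset=1$, and $|\gamma_U|\le2^{|U|}$ by Möbius inversion. Conditioning on all pairs except $e$ gives
$$\varrho(F+e)=\sum_{U\in\mathcal U}\gamma_Up^{|U|}\varrho(F\cup U).\tag{17}$$

Build $U$ one blocker at a time. By the definition of $\chi$, a blocker adding $s\ge1$ edges adds at most $\chi s$ vertices. So for $i\le J+k$ there are at most $(Dn^\chi)^i$ sets $U$ of size $i$, where $D=(\log n)^{O(1)}$.

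For $1\le j\le J$ and $F\subseteq G$ we have
$$\Big|\mathbf 1(\kappa_e=0)-\sum_{|U|<j}\gamma_UX_U\Big|\le4^{j+k}\sum_{j\le|U|<j+k}X_U.\tag{18}$$
Indeed, the left side vanishes if every $U\subseteq G$ has size less than $j$. Otherwise each smaller $U\subseteq G$ extends to a member of $\mathcal U$ in $G$ with size in $[j,j+k)$, and that member has at most $2^{j+k}$ subsets.

Let $\mathcal E_j$ be the largest error, over $|F|\le J+1-j$, made by replacing $\varrho(F)$ by its Taylor polynomial in $p$ of degree less than $j$. Then $\mathcal E_0\le1$. Removing the edges of $F$ one at a time and using (17) and (18) gives, for $Dy\le1$,
$$\mathcal E_j\le J\Big(\sum_{1\le i<j}(2Dy)^i\mathcal E_{j-i}+k4^{j+k}(Dy)^j\Big).$$
By induction, $\mathcal E_j\le(D_1y)^j$ with $D_1=O(JD)$. Letting $p\to0$ also bounds the $j$th Taylor coefficient of $\varrho(K_2)$ by $(D_1n^\chi)^j$.

Put $p_0=(2D_1n^\chi)^{-1}$ and $\varphi(p)=\sum_{j\le J}c_jp^j$. From
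$$\frac{\partial}{\partial p}\log P_p=\frac{N(\varrho(K_2)-1)}{1-p}$$
we obtain $c_0=c_1=0$ and $|c_j|\le Np_0^{1-j}$ for $j\le J$. We also obtain
$$\log P_p=\varphi(p)+O\big(N(p/p_0)^J\big)\qquad(p\le p_0).$$
For $p\le2p_0/\log n$ the error is $O(n^{-A})$. This proves the first assertion.

For complex $|p|\le p_0/2$ we have $\varphi'(p)/N=O(|p|/p_0)$. So the stationarity equation
$$d=p+p(1-p)\varphi'(p)/N$$
has an analytic solution $p=d(1+O(|d|/p_0))$ on a disc $|d|\le cp_0$, for a constant $c>0$. Let $\hat\varphi(d)$ be (1) evaluated at this solution, with $\varphi$ in place of the series.

The function $\hat\varphi$ is $O(N)$ on the disc, and its coefficients up to degree $J$ are the $\hat c_j$. By Cauchy's estimate, $\hat\varphi(d)=\sum_{j\le J}\hat c_jd^j+o(1)$ for $d\le p_0/\log n$.

If $m\to\infty$, the central and local limit arguments of Section 7 apply with $\sigma^2=m$, $\lambda=p/(1-p)$ and $qW_e=\lambda\mathbf 1(e\text{ open})$. The only extra input is $\lambda\mathbb ES_e=O(n^{h-2}p^{k-1})=O(1)$. They give $\mu(|G|=m)\sim(2\pi m)^{-1/2}$. Bayes' rule and Stirling's formula then give $\log P_m=\hat\varphi(d)+o(1)$.

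If $m$ is bounded, the expected number of copies of $H$ is $o(1)$, and $\hat\varphi(d)=O(md/p_0)=o(1)$. This completes the proof. ∎
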